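\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[text={6in,8.6in},centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{den}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sc}{\mathsf{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Lip}{\operatorname{Lip}_c}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ess}{\lambda_{\mathrm{ess}}}

\begin{document}

\title[Spectrum and scalar curvature on Cartan-Hadamard manifolds]{Spectral gap, discrete spectrum and scalar curvature \\ on three-dimensional Cartan-Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\scriptsize
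\noindent{\bf Abstract}. We study the Laplacian on an arbitrary Cartan-Hadamard manifold of dimension three, with no lower bound on the curvature. We show that its $k$-th min-max value is comparable, up to universal constants, to $R_k^{-2}$, where $R_k$ is the supremum of the radii $R$ of $k$ disjoint balls each carrying total scalar curvature at most $R$ in absolute value. This gives necessary and sufficient conditions for a spectral gap and for discreteness of the spectrum. In particular, in dimension three, the theorems of McKean on the spectral gap and of Donnelly and Li on discrete spectrum remain true when their assumptions are imposed on the scalar curvature only.
\par}

\section{Introduction}

We study the min-max values
\begin{equation}\label{minmax}
\lambda_k:=\inf_{\dim V=k}\ \sup_{f\in V\setminus\{0\}}\frac{\int_M|\nabla f|^2}{\int_M f^2}\,,\qquad k=1,2,\dots,
\end{equation}
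where $M$ is a \emph{Cartan-Hadamard manifold}, that is, it is complete, simply connected and of nonpositive sectional curvature, and $V$ ranges over spaces of compactly supported Lipschitz functions. The number $\lambda_1$ is the bottom of the spectrum of $-\Delta$. The sequence $\lambda_k$ is nondecreasing and tends to the bottom $\ess\in[0,\infty]$ of the essential spectrum, and its terms below $\ess$ are the eigenvalues in that range. One says that $M$ has a \emph{spectral gap} if $\lambda_1>0$, and that the spectrum is \emph{discrete} if $\ess=\infty$.

It is a classical problem to decide from the geometry of $M$ when these two properties hold, see \cite[Chapter III]{SY}. The answer matters for linear and nonlinear diffusion, whose long-time behaviour changes in the presence of a gap, see e.g.\ \cite{GM}. The basic results give sufficient conditions.

\smallskip
\noindent{\bf Bounds on the sectional or Ricci curvature}. Let $M$ be a Cartan-Hadamard manifold of dimension $N\ge2$, and let $\kappa>0$.
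\begin{itemize}
\item (\cite{M}, \cite{Y}) If the sectional curvatures are at most $-\kappa^2$, then the Cheeger constant is at least $(N-1)\kappa$ and $\lambda_1\ge (N-1)^2\kappa^2/4$;
\item (\cite{Se}) if $\mathrm{Ric}\le-\kappa^2$, then $\lambda_1\ge\kappa^2/4$;
\item (\cite{DL}) if the sectional curvatures tend to $-\infty$ at infinity, then the spectrum is discrete.
\end{itemize}

These statements come from comparison estimates along the geodesics issuing from a pole, which require curvature in \emph{every} radial direction. A bound on the scalar curvature $\Sc$ does not provide it. On $\mathbb H^2\times\R$, for instance, the distance $r$ from a point satisfies $\Delta r=2/r$ along the vertical geodesic through that point, exactly as in $\R^3$. Scalar curvature is known to control the spectrum in the opposite direction: in dimension three, $\Sc\ge-6$ implies $\lambda_1\le1$ under suitable topological assumptions \cite{MW}. To our knowledge it was not known whether a negative \emph{upper} bound on $\Sc$ forces a spectral gap, and no characterization of discreteness by curvature was available. We settle both questions for $N=3$.

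The closest earlier work concerns filling inequalities. Improving a theorem of Wenger \cite{W}, Peteranderl \cite{P} proved a linear isoperimetric inequality, in dimensions at or above the asymptotic rank, for Hadamard spaces of finite asymptotic Nagata dimension. Cartan-Hadamard three-manifolds have finite Nagata dimension by a theorem of J{\o}rgensen and Lang \cite{JL}. Hence such a manifold has a spectral gap whenever its asymptotic rank is at most two, see also \cite[Corollary 4.5]{PS}. That condition concerns asymptotic cones rather than curvature, and it gives no information on $\lambda_k$ for large $k$. Our estimate of $\lambda_1$ can be seen as a quantitative counterpart of this result, with the rank replaced by a local curvature integral. We use \cite{JL}, but neither \cite{P} nor \cite{W}.

\smallskip
\noindent{\bf Bounds on the scalar curvature}. Let $M$ be a Cartan-Hadamard manifold of dimension three. We prove the following.
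\begin{itemize}
\item (see Theorem \ref{main}) Every $\lambda_k$, and hence $\ess$, is determined up to a universal factor by the integrals of $\Sc$ over balls;
\item (see Theorem \ref{gap}) there is a spectral gap if and only if $\inf_x\int_{B_R(x)}|\Sc|>0$ for some $R$. If $\Sc\le-\kappa^2$, then $\lambda_1\ge c\,\kappa^2$ with $c>0$ universal;
\item (see Theorem \ref{discrete}) the spectrum is discrete if and only if, for every $R$, $\int_{B_R(x)}|\Sc|\to\infty$ as $x\to\infty$.
\end{itemize}

Thus $|\Sc|$ acts on the spectrum much as a potential does for a Schr\"odinger operator. The first statement has the form of the Fefferman-Phong estimates \cite{F}, with the critical radius used in \cite{Sh}, and the last one has the form of Molchanov's one-dimensional criterion \cite{Mo}. No regularity of this potential is assumed: the curvature may be unbounded and concentrated on very thin sets. Our lower bounds hold with very small constants, and we do not determine the optimal ones. We make no claim in dimension $N\ge4$.

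Section 2 collects notation, comparison results and the two facts that are special to dimension three. The results are stated in Section 3. In Section 4 we show that a function with small gradient must charge a point around which volume grows in a Euclidean way. The proofs are completed in Section 5.

\section{Preliminaries}

\subsection{Notation}
From now on we assume that
\begin{equation}\label{H}
M\ \text{is a smooth Cartan-Hadamard manifold of dimension three.}
\end{equation}
We write $d$ for the distance, $B_R(x)$ for open balls and $|A|$ for the volume of a set $A$. Integrals are taken with respect to the volume, and over $M$ unless otherwise indicated. The space of compactly supported Lipschitz functions is $\Lip(M)$, and
\[
h:=\inf_{f\in\Lip(M)\setminus\{0\}}\frac{\int|\nabla f|}{\int|f|}
\]
is the Cheeger constant. Cheeger's inequality states that $\lambda_1\ge h^2/4$. Geodesics are parametrized with constant speed. A constant is \emph{universal} if it depends on nothing, in particular not on $M$.

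\subsection{Comparison results}
We shall use the following standard facts, see \cite[Part II]{BH} and \cite{Ch}. Geodesic triangles satisfy the CAT(0) inequality. If $c_1,c_2$ are geodesics, then $t\mapsto d(c_1(t),c_2(t))$ is convex; in particular distance functions and balls are convex. The exponential maps do not decrease distances, and a Jacobi field vanishing at a point has nondecreasing norm from that point on. If $r$ is the distance from a point, then $\Delta r\ge2/r$, and the volume element in polar coordinates is at least the Euclidean one. Finally, the heat kernel satisfies \cite{DGM}
\begin{equation}\label{heat}
p_t(x,x)\le(4\pi t)^{-3/2}\qquad\text{for all } x\in M,\ t>0\,.
\end{equation}

\begin{lem}\label{pack}
For every integer $n\ge1$, each ball $B_R(x)$ contains $n^3$ pairwise disjoint balls of radius $R/(2n)$.
\end{lem}
\begin{proof}
Divide a cube of side $R$ centred at the origin of $T_xM$ into $n^3$ equal cubes. The images of their centres under $\exp_x$ are at mutual distance at least $R/n$, and at distance at most $\frac{\sqrt3}{2}(R-R/n)$ from $x$.
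\end{proof}

\subsection{Two consequences of the main assumption}
Both facts below rest on the topology of surfaces. The first one is a known application of the Gauss-Bonnet theorem to geodesic spheres, see e.g.\ \cite{G}.

\begin{lem}\label{GB}
Let $x\in M$, $r:=d(x,\cdot)$ and $R>0$. Then
\begin{equation}\label{eqGB}
\frac14\int_{B_R(x)}(R-r)^2\,|\Sc|\ \le\ |B_R(x)|-\frac43\pi R^3\ \le\ \frac12\int_{B_R(x)}(R-r)^2\,|\Sc|\,.
\end{equation}
\end{lem}
\begin{proof}
Put $V(t):=|B_t(x)|$ and $\nu:=\nabla r$. Let $A$ be the shape operator of $\partial B_t(x)$, and $K$ the sectional curvature of $M$ on its tangent planes. The Riccati equation gives
\[
V'''(t)=\int_{\partial B_t(x)}\big(2\det A-\mathrm{Ric}(\nu,\nu)\big)\,.
\]
The Gauss curvature of $\partial B_t(x)$ is $\det A+K$, and $\Sc=2K+2\,\mathrm{Ric}(\nu,\nu)$. By the Gauss-Bonnet theorem,
\[
V'''(t)=8\pi+\int_{\partial B_t(x)}\Big(\frac{|\Sc|}2+|K|\Big)\,.
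\]
Since $|K|\le|\Sc|/2$ and $V(0)=V'(0)=V''(0)=0$, three integrations yield \eqref{eqGB}.
\end{proof}

The second fact is \cite[Theorem 3]{JL}, which builds on \cite{FP}: \emph{there is a universal constant $c_*$ such that, under \eqref{H} and for every $s>0$, $M$ has a cover by sets of diameter at most $c_*s$ of which each closed ball of radius $s$ meets at most four.} We need it in the following form.

\begin{lem}\label{partition}
There is a universal constant $C_*$ with the following property. For every $R>0$, each nonnegative $f\in\Lip(M)$ is a finite sum of nonnegative functions $f_j\in\Lip(M)$ such that
\[
\operatorname{diam}(\supp f_j)\le R\,,\qquad \sum_j\int|\nabla f_j|\le\int|\nabla f|+\frac{C_*}{R}\int f\,.
\]
\end{lem}
\begin{proof}
Let $\{A_j\}$ be the above cover for $s:=R/(c_*+1)$. Set $\phi_j:=(1-2d(\cdot,A_j)/s)_+$ and $\chi_j:=\phi_j/\sum_i\phi_i$. We have $\sum_i\phi_i\ge1$, and on any ball of radius $s/2$ all but at most four of the $\phi_j$ vanish. Hence $\sum_j|\nabla\chi_j|\le2\sum_j|\nabla\phi_j|\le16/s$. Take $f_j:=\chi_jf$ and $C_*:=16(c_*+1)$.
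\end{proof}

\section{Statements of the main results}

We call a ball $B_R(x)$ \emph{almost flat} if
\[
\int_{B_R(x)}|\Sc|\le R\,.
\]
This condition is invariant under rescaling of the metric. For $k\ge1$ we set
\[
R_k:=\sup\{R>0:\ M\text{ contains $k$ pairwise disjoint almost flat balls of radius }R\}\,.
\]
The sequence $R_k\in(0,\infty]$ is nonincreasing, and we denote its limit by $R_\infty$. We use the conventions $1/\infty=0$ and $1/0=\infty$. Our first result estimates all the values \eqref{minmax}.

\begin{thm}\label{main}
Assume \eqref{H}. There is a universal constant $c>0$ such that
\[
\frac{c}{R_k^2}\le\lambda_k\le\frac{12}{R_k^2}\quad\text{for all } k\ge1\,,\qquad\qquad \frac{c}{R_\infty^2}\le\ess\le\frac{12}{R_\infty^2}\,.
\]
\end{thm}

For $k=1$ the same scale also governs the Cheeger constant, and we obtain a characterization of the spectral gap.

\begin{thm}\label{gap}
Assume \eqref{H}. There is a universal constant $c>0$ such that $c/R_1\le h\le7/R_1$. The following conditions are equivalent:
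\begin{enumerate}[(i)]
\item $\lambda_1>0$;
\item $h>0$;
\item there exist $\rho,\delta>0$ such that $\int_{B_\rho(x)}|\Sc|\ge\delta$ for all $x\in M$.
\end{enumerate}
Moreover, if $\Sc\le-\kappa^2$ for some $\kappa>0$, then
\begin{equation}\label{mckean}
h\ge 2c\,\kappa\,,\qquad \lambda_1\ge c^2\kappa^2\,,
\end{equation}
and, $r$ being the distance from any given point,
\begin{equation}\label{hardy}
\int|\nabla f|^2\ge\frac14\int\frac{f^2}{r^2}+\frac{c^2\kappa^2}{4}\int f^2\qquad\text{for all } f\in\Lip(M)\,.
\end{equation}
\end{thm}

Without its last term, \eqref{hardy} is the Hardy inequality of \cite{Ca}. Theorems \ref{main} and \ref{gap} also show that Buser's inequality $\lambda_1\le Ch^2$, proved in \cite{B} for nonnegative Ricci curvature, holds under \eqref{H} with a universal $C$.

\begin{oss}
The sign condition on the sectional curvature cannot be dropped. The three-torus carries a metric of constant negative scalar curvature \cite{KW}, and its universal cover is bi-Lipschitz equivalent to $\R^3$, so it has no gap. As for the constants, the product of a line with a hyperbolic plane has $\Sc=-\kappa^2$ and $\lambda_1=\kappa^2/8$. We do not know whether $1/8$ is the optimal constant in the second inequality of \eqref{mckean}.
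\end{oss}

We next characterize discreteness of the spectrum.

\begin{thm}\label{discrete}
Assume \eqref{H}. The following conditions are equivalent:
\begin{enumerate}[(i)]
\item the spectrum of $-\Delta$ is discrete;
\item for every $R>0$, $\int_{B_R(x)}|\Sc|\to\infty$ as $x\to\infty$;
\item for every $R>0$, $|B_R(x)|\to\infty$ as $x\to\infty$.
\end{enumerate}
In particular, the spectrum is discrete if $\Sc(x)\to-\infty$ as $x\to\infty$.
\end{thm}

\begin{oss}
Consider on $\R^3$ the metric $dx^2+dy^2+w^2dz^2$ with $w:=\exp\{(1+z^2)(x^2+y^2)\}$. It is complete, and it has nonpositive curvature because $w$ is convex in $(x,y)$. The planes $\{z=\text{const}\}$ are flat and totally geodesic, so \cite{DL} does not apply. However,
\[
\Sc=-8(1+z^2)-8(1+z^2)^2(x^2+y^2)\,,
\]
and the spectrum is discrete by Theorem \ref{discrete}.
\end{oss}

All the lower bounds above follow from one inequality. Let
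\[
\cF_R:=\{x\in M:\ |B_R(x)|\le C_0R^3\}\,,\qquad C_0:=8000\,.
\]
This is the closed set of points at which volume growth is Euclidean at scale $R$. The next theorem is a linear isoperimetric inequality away from it.

\begin{thm}\label{key}
Assume \eqref{H}. There is a universal constant $C_1\ge16$ such that
\begin{equation}\label{eqkey}
\int|f|\le C_1\left(R\int|\nabla f|+\int_{\cF_R}|f|\right)\qquad\text{for all } R>0,\ f\in\Lip(M)\,.
\end{equation}
\end{thm}

\section{A family of almost affine distance functions}\label{general}

Suppose that \eqref{eqkey} fails badly for some $f$. We shall cut $f$ into pieces and slide them along geodesics, until one piece lies in a convex set on which three distance functions are almost affine and almost orthogonal. These functions will produce a point of $\cF_R$ where there should be none. The configurations we use are a large-scale version of the strainers of \cite{BGP}, \cite{LN}; large-scale strainers also appear in \cite{P2}. Throughout this section
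\[
\eta:=10^{-4}\,,\qquad \Gamma:=8\eta^{-2}\,.
\]

\subsection{Moving test functions along geodesics}
Given $p\in M$, $t\ge0$ and $x\ne p$, let $\Psi_t(x)$ be the point at distance $d(p,x)+t$ from $p$ on the ray from $p$ through $x$.

\begin{lem}\label{shift}
Let $T>0$, and let $g\in\Lip(M)$ have support disjoint from $\overline{B_T(p)}$. Then $g\circ\Psi_T$, extended by zero at $p$, belongs to $\Lip(M)$, and
\[
\int|\nabla(g\circ\Psi_T)|\le\int|\nabla g|\,,\qquad \int|g\circ\Psi_T-g|\le T\int|\nabla g|\,.
\]
\end{lem}
\begin{proof}
The map $\Psi_t$ is a diffeomorphism of $M\setminus\{p\}$ onto the complement of the closed ball of radius $t$ about $p$. Its differential preserves the unit radial field, and it maps vectors tangent to spheres to vectors tangent to spheres without shortening them. So all its singular values are at least $1$, and its Jacobian $J_t$ satisfies $J_t\ge\|D\Psi_t\|\ge1$. A change of variables gives the first inequality, and also $\int|\nabla g|\circ\Psi_t\le\int|\nabla g|$. The second inequality follows, since $|g\circ\Psi_T-g|\le\int_0^T|\nabla g|\circ\Psi_t\,dt$ almost everywhere.
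\end{proof}

\begin{den}
Let $f\in\Lip(M)$ be nonnegative and $\ell>0$. A point $x$ is \emph{$\ell$-deep} for $f$ if $f(x)>0$ and, for every unit vector $w\in T_xM$, there is a unit vector $v\in T_xM$ with
\[
|v-w|<\eta\,,\qquad f(\exp_x(\ell v))>0\,,\qquad f(\exp_x(-\ell v))>0\,.
\]
The $\ell$-deep points form an open set, whose complement we denote by $N_\ell(f)$.
\end{den}

Most of the mass of a function with small gradient is carried by deep points. The proof uses the invariance of the Liouville measure, in the spirit of \cite{Cr}.

\begin{lem}\label{deep}
We have $\int_{N_\ell(f)}f\le\Gamma\ell\int|\nabla f|$.
\end{lem}
\begin{proof}
Give each unit tangent sphere its uniform probability measure. A cap $\{|v-w|<\eta\}$ then has measure $\eta^2/4$. For almost every unit tangent vector $(x,v)$ such that $f$ vanishes at one of the points $\exp_x(\pm\ell v)$, we have
\[
f(x)\le\int_{-\ell}^{\ell}|\nabla f|(\exp_x(sv))\,ds\,.
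\]
If $x\in N_\ell(f)$ and $f(x)>0$, the directions $v$ with this vanishing property include a whole cap. We integrate over the unit tangent bundle. Since the geodesic flow preserves its measure, we get $\frac{\eta^2}{4}\int_{N_\ell(f)}f\le2\ell\int|\nabla f|$.
\end{proof}

\subsection{Frames}

\begin{den}
Let $E\subset M$ be compact and convex, and let $k\in\{0,1,2,3\}$. A \emph{$k$-frame} on $E$ consists of points $p_i,q_i\in M\setminus E$, $1\le i\le k$, such that the functions $F_i:=d(p_i,\cdot)$ and $G_i:=d(q_i,\cdot)$ satisfy, on $E$,
\begin{gather}
F_i+G_i\le d(p_i,q_i)+1\qquad\text{for } 1\le i\le k\,,\label{F1}\\
\langle\nabla F_j,\nabla F_i\rangle\ge-5\eta\,,\quad \langle\nabla G_j,\nabla F_i\rangle\ge-5\eta\qquad\text{for } 1\le j<i\le k\,.\label{F2}
\end{gather}
For $k=0$ there is no condition.
\end{den}

By \eqref{F1} and the triangle inequality, the oscillation of $F_i+G_i$ on $E$ is at most $1$. Since $F_i$ and $G_i$ are both convex, every geodesic $c:[0,1]\to E$ therefore satisfies
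\begin{equation}\label{affine}
0\le(1-t)F_i(c(0))+tF_i(c(1))-F_i(c(t))\le1\qquad\text{for all } t\in[0,1]\,.
\end{equation}

\begin{lem}\label{linear}
Let $f\ge0$ be supported in a set $E$ carrying a $k$-frame, and let $x$ be $\ell$-deep for $f$, with $\ell\ge1/\eta$.
\begin{enumerate}[(i)]
\item For every unit vector $w\in T_xM$ there are $y^+,y^-\in E$ with $d(x,y^\pm)=\ell$ and
\[
\big|F_i(y^\pm)-F_i(x)\mp\ell\langle\nabla F_i(x),w\rangle\big|\le3\eta\ell\qquad\text{for } 1\le i\le k\,.
\]
\item If $i\ne j$, then $|\langle\nabla F_i(x),\nabla F_j(x)\rangle|\le7\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $v$ as in the definition of a deep point, and put $y^\pm:=\exp_x(\pm\ell v)\in E$. The two numbers
\[
F_i(y^\pm)-F_i(x)\mp\ell\langle\nabla F_i(x),v\rangle
\]
are nonnegative by convexity. Their sum is at most $2\le2\eta\ell$, by \eqref{affine} with $t=1/2$. Replacing $v$ by $w$ changes each of them by at most $\eta\ell$. This proves (i).

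Next let $u:=\nabla F_j(x)+\nabla G_j(x)$. If $u\ne0$, take $w=u/|u|$, with $v$ and $y^+$ as above. By convexity,
\[
(1-\eta)\ell\,|u|\le\ell\langle u,v\rangle\le(F_j+G_j)(y^+)-(F_j+G_j)(x)\le1\,.
\]
Thus $|u|\le2\eta$. For $j<i$, \eqref{F2} now gives
\[
-5\eta\le\langle\nabla F_j,\nabla F_i\rangle\le2\eta-\langle\nabla G_j,\nabla F_i\rangle\le7\eta\qquad\text{at } x\,.\qedhere
\]
\end{proof}

Fix a Borel set $Z\subset M$ and define
\[
\cQ(f):=\int|\nabla f|+\int_Zf\,.
\]
We say that $f\in\Lip(M)$ is \emph{$\varepsilon$-admissible} if $f\ge0$, $f\not\equiv0$ and $\cQ(f)\le\varepsilon\int f$.

\begin{pro}[Extension of a frame]\label{extend}
For every $\varepsilon\in(0,1)$ there is $\varepsilon'\in(0,1)$, depending only on $\varepsilon$, with the following property. Let $k\le2$, and suppose that an $\varepsilon'$-admissible function $f$ is supported in a set $E$ carrying a $k$-frame. Then some $\varepsilon$-admissible function is supported in a set carrying a $(k+1)$-frame.
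\end{pro}
\begin{proof}
We define, in this order,
\begin{gather*}
R:=\frac{4C_*}{\varepsilon}\,,\qquad T:=R^2+R\,,\qquad \delta:=\frac{\varepsilon}{4(1+T)}\,,\\
a:=\frac{2C_*}{\delta}\,,\qquad \ell:=\frac{a+T+1}{\eta}\,,\qquad \varepsilon':=\frac{\delta}{2(1+\Gamma\ell)}\,.
\end{gather*}

\emph{Step 1: localization near a deep point.} Decompose $f=\sum_jf_j$ by Lemma \ref{partition} at scale $a$. By Lemma \ref{deep},
\[
\sum_j\left(\cQ(f_j)+\int_{N_\ell(f)}f_j\right)\le\left((1+\Gamma\ell)\varepsilon'+\frac{C_*}a\right)\int f=\delta\sum_j\int f_j\,.
\]
Hence one of the pieces, which we call $g$, is not identically zero and satisfies
\begin{equation}\label{g}
\cQ(g)+\int_{N_\ell(f)}g\le\delta\int g\,.
\end{equation}
As $\delta<1$, the function $g$ is positive at some point $x_0$ which is $\ell$-deep for $f$. Therefore
\[
\supp g\subset E\cap\overline{B_a(x_0)}\,.
\]

\emph{Step 2: the new pole.} Since $k\le2$, there is a unit vector $w\in T_{x_0}M$ orthogonal to $\nabla F_j(x_0)$ for all $j\le k$. Lemma \ref{linear}(i) provides $p\in E$ with $d(x_0,p)=\ell$ and $|F_j(p)-F_j(x_0)|\le3\eta\ell$. By \eqref{F1} we also have $|G_j(p)-G_j(x_0)|\le3\eta\ell+1$. Set
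\[
F:=d(p,\cdot)\,,\qquad E':=E\cap\overline{B_{a+T}(x_0)}\,.
\]
Let $x\in E'$. Because $a+T+1=\eta\ell$, we have
\[
d(x,p)\ge(1-\eta)\ell\,,\qquad F_j(p)-F_j(x)\le4\eta\ell\,,\qquad G_j(p)-G_j(x)\le4\eta\ell\,.
\]
The geodesic from $x$ to $p$ has initial direction $-\nabla F(x)$, and $F_j,G_j$ are convex along it. Since $4\eta/(1-\eta)\le5\eta$, we conclude that
\begin{equation}\label{newF2}
\langle\nabla F_j,\nabla F\rangle\ge-5\eta\,,\quad\langle\nabla G_j,\nabla F\rangle\ge-5\eta\qquad\text{on } E'\,,\ \text{for } j\le k\,.
\end{equation}

\emph{Step 3: the new function.} Decompose $g=\sum_ig_i$ by Lemma \ref{partition} at scale $R$. The support of $g$ is at distance at least $\ell-a>T$ from $p$. So Lemma \ref{shift}, with pole $p$, applies to $g$ and to every $g_i$. Together with \eqref{g} it gives
\[
\sum_i\int g_i\circ\Psi_T=\int g\circ\Psi_T\ge(1-T\delta)\int g\ge\frac12\int g
\]
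and
\begin{align*}
\sum_i\cQ(g_i\circ\Psi_T)&\le\int|\nabla g|+\frac{C_*}R\int g+\int_Zg+T\int|\nabla g|\\
&\le\left((1+T)\delta+\frac{C_*}{R}\right)\int g=\frac\varepsilon2\int g\,.
\end{align*}
Hence $f^*:=g_i\circ\Psi_T$ is $\varepsilon$-admissible for some $i$. Fix such an $i$ and a point $q\in\supp g_i$.

\emph{Step 4: the new frame.} Put $G:=d(q,\cdot)$ and
\[
E^*:=E'\cap\{F+G\le d(p,q)+1\}\cap\{F\le d(p,q)+R-T\}\,.
\]
This set is compact and convex. It does not contain $p$, because $p\notin E'$, and it does not contain $q$, because $T>R$. By \eqref{newF2}, adding the pair $(p,q)$ to the given frame yields a $(k+1)$-frame on $E^*$. It remains to check that $\supp f^*\subset E^*$.

Let $x\in\supp f^*$ and $x^+:=\Psi_T(x)\in\supp g_i$, so that $d(x^+,q)\le R$. The point $x$ lies on the segment from $p\in E$ to $x^+\in E$, at distance $T$ from $x^+$. Thus $x\in E'$, and $F(x)=F(x^+)-T\le d(p,q)+R-T$.

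Finally, take a Euclidean comparison triangle for $(p,x^+,q)$ with vertices $(0,0)$, $(\rho,0)$ and $(\rho+s,y)$, where $\rho=F(x^+)$ and $s^2+y^2\le R^2$. The point $x$ corresponds to $(\rho-T,0)$. Since $T+s\ge R^2$, the CAT(0) inequality gives
\[
G(x)\le\sqrt{(T+s)^2+y^2}\le T+s+\frac{y^2}{2(T+s)}\le T+s+1\,.
\]
As $F(x)=\rho-T$ and $d(p,q)\ge\rho+s$, we obtain $F(x)+G(x)\le d(p,q)+1$. Hence $x\in E^*$.
\end{proof}

A full frame bounds the volume of an entire ball, including the part of it that the test function does not see. The reason is topological.

\begin{pro}[Volume bound]\label{cube}
Let $L:=1/\eta=10^4$. Let $f\ge0$ be supported in a set $E$ carrying a $3$-frame, and let $x$ be $L$-deep for $f$. Then $x\in\cF_{1000}$.
\end{pro}
\begin{proof}
Define $\mathbf F:M\to\R^3$ by $\mathbf F_i:=F_i-F_i(x)$. We write $|\cdot|_\infty$ for the maximum norm and $e_1,e_2,e_3$ for the standard basis of $\R^3$. Lemma \ref{linear}, applied with $w=\nabla F_i(x)$, gives points $y_i^\pm\in E$ such that
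\begin{equation}\label{vertices}
d(x,y_i^\pm)=L\,,\qquad|\mathbf F(y_i^\pm)\mp Le_i|_\infty\le10\,.
\end{equation}

Let $D:=E\cap\overline{B_L(x)}$, which is convex. For $z\in D$ and $|t|\le1/2$, let $H_i(z,t)\in D$ be the point at parameter $|t|$ on the geodesic $[0,1]\to M$ that joins $z$ to $y_i^+$ if $t\ge0$, and to $y_i^-$ if $t<0$. By convexity of the distance, $H_i$ is $1$-Lipschitz in $z$ and $2L$-Lipschitz in $t$, and
\[
d(x,H_i(z,t))\le d(x,z)+L|t|\,.
\]
By \eqref{affine} and \eqref{vertices},
\begin{equation}\label{onestep}
\big|\mathbf F(H_i(z,t))-(1-|t|)\,\mathbf F(z)-Lt\,e_i\big|_\infty\le6\,.
\end{equation}

On the cube $Q:=[-\frac12,\frac12]^3$ define
\[
\Phi(t_1,t_2,t_3):=H_3\big(H_2(H_1(x,t_1),t_2),t_3\big)\,.
\]
This map is $2L$-Lipschitz in each variable. Using the area formula for the first estimate, we have
\begin{equation}\label{Phi}
|\Phi(Q)|\le8L^3\,,\qquad d(x,\Phi(t))\le L(|t_1|+|t_2|+|t_3|)\,.
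\end{equation}
Three applications of \eqref{onestep} give
\begin{equation}\label{near}
|\mathbf F_i(\Phi(t))-L\,b_i(t)\,t_i|\le18\,,\qquad i=1,2,3\,,
\end{equation}
where $b_1:=(1-|t_2|)(1-|t_3|)$, $b_2:=1-|t_3|$ and $b_3:=1$ all lie in $[\frac14,1]$.

On the face $\{t_i=\pm\frac12\}$ we therefore have $\pm\mathbf F_i\circ\Phi\ge L/8-18>1000$. This has two consequences. First, the linear homotopy from $\mathbf F\circ\Phi$ to the identity does not vanish on $\partial Q$, so $\deg(\mathbf F\circ\Phi,Q,0)=1$. Second, $\Phi(\partial Q)$ does not meet $B_{1000}(x)$, because each $\mathbf F_i$ is $1$-Lipschitz and vanishes at $x$.

Identify $M$ with $\R^3$ through $\exp_x$. The product formula for the Brouwer degree \cite[Section 5]{D} gives
\[
1=\sum_U\deg(\Phi,Q,U)\,\deg(\mathbf F,U,0)\,,
\]
where $U$ runs over the bounded components of $M\setminus\Phi(\partial Q)$. Choose $U$ for which both factors are nonzero. Then $U\subset\Phi(Q)$, and $U$ contains a zero $y=\Phi(t)$ of $\mathbf F$. By \eqref{near}, $L|t_i|\le72$ for each $i$, so \eqref{Phi} gives $d(x,y)\le216$.

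Thus the connected set $B_{1000}(x)$ meets $U$ and avoids $\Phi(\partial Q)$. It is therefore contained in $U\subset\Phi(Q)$, and
\[
|B_{1000}(x)|\le8L^3=C_0\cdot1000^3\,.\qedhere
\]
\end{proof}

\section{Proofs of the main results}

We first deduce Theorem \ref{key} from Section \ref{general}, and then derive the spectral statements from it.

\subsection{The isoperimetric estimate}

\begin{proof}[\bf Proof of Theorem \ref{key}]
Let $Z:=\cF_{1000}$, $L:=10^4$ and $\varepsilon_3:=1/(2+\Gamma L)$. If $f$ is $\varepsilon_3$-admissible, Lemma \ref{deep} gives
\[
\int_Zf+\int_{N_L(f)}f\le(1+\Gamma L)\,\varepsilon_3\int f<\int f\,,
\]
so $f$ has an $L$-deep point outside $Z$. By Proposition \ref{cube}, no $\varepsilon_3$-admissible function is supported in a set carrying a $3$-frame.

With the notation of Proposition \ref{extend}, put $\varepsilon_2:=\varepsilon_3'$, $\varepsilon_1:=\varepsilon_2'$ and $\varepsilon_0:=\varepsilon_1'$. These constants are universal. Every function in $\Lip(M)$ is supported in a closed ball, which carries a $0$-frame. If an $\varepsilon_0$-admissible function existed, three applications of Proposition \ref{extend} would contradict the previous paragraph. Hence
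\[
\varepsilon_0\int|f|\le\int|\nabla f|+\int_{\cF_{1000}}|f|\qquad\text{for all } f\in\Lip(M)\,.
\]
Given $R>0$, we apply this inequality to the metric multiplied by $(1000/R)^2$, which still satisfies \eqref{H}. We obtain \eqref{eqkey} with $C_1:=\max\{16,1/\varepsilon_0\}$.
\end{proof}

\subsection{Eigenvalue estimates}

Two lemmas are needed. The first passes from volume to curvature, and the second bounds the number of min-max values below a given level.

\begin{lem}\label{subball}
If $x\in\cF_R$, then $B_{R/2}(x)$ contains an almost flat ball of radius $R/4000$.
\end{lem}
\begin{proof}
By \eqref{eqGB}, $\int_{B_{R/2}(x)}|\Sc|\le16\,C_0R$. By Lemma \ref{pack}, $B_{R/2}(x)$ contains $10^9$ disjoint balls of radius $R/4000$. On one of them the integral of $|\Sc|$ is at most $16\,C_0R/10^9<R/4000$.
\end{proof}

\begin{lem}\label{count}
Let $\lambda>\lambda_k$ and $R:=1/(4C_1\sqrt\lambda)$. Then $|\cF_R|\ge k\,C_0R^3$.
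\end{lem}
\begin{proof}
Since $\lambda>\lambda_k$, the spectral subspace of $-\Delta$ corresponding to $[0,\lambda]$ contains $k$ orthonormal functions $f_1,\dots,f_k$. They belong to $H^1(M)$ and satisfy $\int|\nabla f_j|^2\le\lambda$. Applying \eqref{eqkey} to squares, we get
\[
\int f^2\le C_1\left(2R\,\|f\|_2\|\nabla f\|_2+\int_{\cF_R}f^2\right),
\]
first for $f\in\Lip(M)$ and then, by density, for $f\in H^1(M)$. By the choice of $R$, this gives
\begin{equation}\label{conc}
1\le2C_1\int_{\cF_R}f_j^2\qquad\text{for } j=1,\dots,k\,.
\end{equation}

Let $t:=1/\lambda$. Any $f$ of unit norm in the span of the $f_j$ can be written as $e^{t\Delta/2}g$ with $\|g\|_2^2\le e^{\lambda t}=e$. By the Cauchy-Schwarz inequality and \eqref{heat},
\[
f(x)^2\le e\,p_t(x,x)\le\lambda^{3/2}\,.
\]
Maximizing over $f$ at a fixed $x$ yields $\sum_jf_j(x)^2\le\lambda^{3/2}$. Summing \eqref{conc} over $j$, we find $k\le2C_1\lambda^{3/2}|\cF_R|$, that is, $|\cF_R|\ge32\,C_1^2\,kR^3$. Finally, $32\,C_1^2\ge C_0$ because $C_1\ge16$.
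\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $B_R(x)$ be almost flat. Then $|B_R(x)|\le(\frac43\pi+\frac12)R^3$ by \eqref{eqGB}. The function $f:=(R-d(x,\cdot))_+$ satisfies
\begin{equation}\label{cone}
\int|\nabla f|^2=|B_R(x)|\,,\qquad\int f^2\ge4\pi\int_0^R(R-r)^2r^2\,dr=\frac{2\pi}{15}R^5\,,
\end{equation}
so its Rayleigh quotient is at most $12/R^2$. Using $k$ disjoint almost flat balls, we obtain $\lambda_k\le12/R_k^2$.

Conversely, let $\lambda>\lambda_k$, and let $R$ be as in Lemma \ref{count}. A ball of radius $R$ centred in $\cF_R$ has volume at most $C_0R^3$, so fewer than $k$ such balls cannot cover $\cF_R$. We can therefore choose, one after the other, points $x_1,\dots,x_k\in\cF_R$ at mutual distance at least $R$. The balls $B_{R/2}(x_j)$ are disjoint, and by Lemma \ref{subball} each contains an almost flat ball of radius $R/4000$. Hence
\[
R_k\ge\frac{1}{16000\,C_1\sqrt\lambda}\,.
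\]
Letting $\lambda\downarrow\lambda_k$ proves the lower bound. The estimates for $\ess$ follow by letting $k\to\infty$.
\end{proof}

\subsection{Spectral gap and discreteness}

\begin{proof}[\bf Proof of Theorem \ref{gap}]
If $R>4000R_1$, then $\cF_R$ is empty by Lemma \ref{subball}, and \eqref{eqkey} gives $h\ge1/(C_1R)$. Thus $h\ge c/R_1$ with $c:=1/(4000\,C_1)$. On the other hand, $h\le2\sqrt{\lambda_1}\le7/R_1$ by Cheeger's inequality and Theorem \ref{main}. In particular, each of (i) and (ii) is equivalent to $R_1<\infty$.

If $R_1<\infty$, then (iii) holds with $\delta=\rho$ for any $\rho>R_1$. Conversely, assume (iii), and let $B_R(x)$ be almost flat with $R\ge2\rho$. Lemma \ref{pack}, with $n=\lfloor R/(2\rho)\rfloor\ge R/(4\rho)$, shows that $\delta\,(R/(4\rho))^3\le R$. Therefore
\[
R_1\le\max\big\{2\rho,\ 8\sqrt{\rho^3/\delta}\,\big\}<\infty\,.
\]

Now let $\Sc\le-\kappa^2$. The radius of an almost flat ball satisfies $\frac43\pi\kappa^2R^3\le R$, so $R_1\le1/(2\kappa)$. This gives $h\ge2c\kappa$, and Cheeger's inequality completes the proof of \eqref{mckean}.

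Since points have zero capacity, it is enough to prove \eqref{hardy} for smooth $f$ with compact support in $\{r>0\}$. Write $f=r^{-1/2}g$. An integration by parts and the bound $\Delta r\ge2/r$ give
\begin{equation}\label{ground}
\int|\nabla f|^2=\int\frac{|\nabla g|^2}{r}+\int\left(\frac{\Delta r}{2r}-\frac{3}{4r^2}\right)f^2\ge\int\frac{|\nabla g|^2}r+\frac14\int\frac{f^2}{r^2}\,.
\end{equation}
Moreover $\operatorname{div}(\nabla r/r)\ge1/r^2$, whence $\int g^2/r^2\le\int|\nabla(g^2)|/r$. Testing the definition of $h$ with $g^2/r$, we get
\[
h\int\frac{g^2}r\le\int\frac{|\nabla(g^2)|}{r}+\int\frac{g^2}{r^2}\le4\left(\int\frac{g^2}r\right)^{1/2}\left(\int\frac{|\nabla g|^2}{r}\right)^{1/2}.
\]
Thus $\int|\nabla g|^2/r\ge\frac{h^2}{16}\int f^2$, and \eqref{hardy} follows from \eqref{ground} and \eqref{mckean}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{discrete}]
By \eqref{eqGB},
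\[
\frac{R^2}{16}\int_{B_{R/2}(x)}|\Sc|\le|B_R(x)|-\frac43\pi R^3\le\frac{R^2}2\int_{B_R(x)}|\Sc|\,,
\]
so (ii) and (iii) are equivalent.

If (iii) holds, then every set $\cF_R$ is bounded and has finite volume. By Lemma \ref{count}, for each $\lambda>0$ only finitely many $\lambda_k$ are smaller than $\lambda$. This is (i).

If (iii) fails, there are $R>0$ and infinitely many disjoint balls $B_R(x_j)$ whose volumes are uniformly bounded. By \eqref{cone}, the functions $(R-d(x_j,\cdot))_+$ have uniformly bounded Rayleigh quotients. Hence $\sup_k\lambda_k<\infty$, and (i) fails.

Finally, if $\Sc\to-\infty$ at infinity, then (ii) holds because $|B_R(x)|\ge\frac43\pi R^3$.
\end{proof}

\end{document}
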